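\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newcommand{\nc}{\newcommand}
\nc\on{\operatorname}\nc\ssec{\subsection}
\nc\CC{\mathbb C}\nc\ZZ{\mathbb Z}
\nc\g{\mathfrak g}\nc\ft{\mathfrak t}\nc\fb{\mathfrak b}\nc\fl{\mathfrak l}
\nc\fu{\mathfrak u}\nc\m{\mathfrak m}\nc\n{\mathfrak n}\nc\fX{\mathfrak X}
\nc\C{\mathcal C}\nc\Ch{\widehat{\mathcal C}}\nc\Sh{\widehat S}
\nc\R{\mathcal R}\nc\B{\mathcal B}\nc\CH{\mathcal H}\nc\CO{\mathcal O}
\nc\CL{\mathcal L}\nc\CV{\mathcal V}\nc\CE{\mathcal E}\nc\CM{\mathcal M}
\nc\gt{\widetilde{\mathfrak g}}\nc\ba{\mathbf a}
\nc\Fl{\on{Fl}}\nc\Hom{\on{Hom}}\nc\sgn{\on{sgn}}
\nc\spc{\on{sp}}\nc\res{\on{res}}

\begin{document}

\title[The center of the graded small quantum group]
{The center of the graded small quantum group is not the cohomology of the affine Springer fiber}
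\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

\ssec{}
Let $G$ be a simple simply-connected complex group with maximal torus $T$ and weight lattice $X$. Let $\fu_0$ be the principal block of the corresponding {\it small} quantum group. Describing the center $Z(\fu_0)$ is an old problem. It was expressed through coherent cohomology of the Springer resolution in \cite{BL}, and computations in low rank led to the conjectures of \cite{LQ1}, \cite{LQ2}.

Bezrukavnikov, Boixeda Alvarez, Shan and Vasserot proposed a topological answer in \cite{BBSV}. They consider the category $\C$ of $X$-graded $\fu_0$-modules, and prove that the center of its deformation $\Ch$ is the equivariant cohomology of an affine Springer fiber $\Fl_\gamma$. Specialization gives a map
$$\ba:H^\bullet(\Fl_\gamma)\to Z(\C).$$
Their Conjecture A predicts, for every $G$, that $\ba$ is an isomorphism, and in particular that it identifies $H^\bullet(\Fl_\gamma)^X$ with $Z(\fu_0)^T$. The topological side of this picture has been studied further in \cite{BAL}, \cite{HKL} and \cite{BBMY}.

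\ssec{}
We show that the conjecture is false for every $G$ which is not of type $A$. For such $G$ the map $\ba$ is not surjective, and it is not injective even on $X$-invariants. In types $E_6,E_7,E_8,F_4$ its image does not contain $Z(\fu_0)^T$. This is Theorem~\ref{main}.

The method comes from the work of Arkhipov and Gaitsgory \cite{AG}. They show that the category of modules over the small quantum group is a {\it de-equivariantization}. Its objects are objects of a $G$-equivariant category equipped with an action of the algebra $\CC[G]$. One returns to ordinary modules by taking the fiber at $1\in G$, and graded modules are the $T$-equivariant objects.

We apply this principle to traces rather than to objects. The centers of $\C$ and $\Ch$ are dual to one module of traces. In a geometric model of $\Ch$, that module is obtained from a $G$-equivariant sheaf on $\g\times G$ by restricting to $\ft\times T$ and taking $T$-invariants. The sheaf on $\g\times G$ is sensitive to the nilpotent orbits of $G$, whereas the answer predicted by the conjecture depends, near $1\in T$, only on the Weyl group. Non-special nilpotent orbits make the two disagree.

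\ssec{}
The paper is organized as follows.

In Sect.~1 we recall the map $\ba$.

In Sect.~2 we state the main theorem and reduce it to two properties of a module $C$.

In Sect.~3 we use de-equivariantization to replace $C$ by a module built from the commuting variety.

In Sect.~4 we study the latter module by means of the Springer correspondence.

In Sect.~5 we prove the assertions which hold for all groups not of type $A$.

Finally, in Sect.~6 we treat the types $E_6,E_7,E_8$ and $F_4$.

\medskip

We make no claim about type $A$, or about the clause of Conjecture A which concerns $G$-invariants.

\ssec{Acknowledgments}
Besides \cite{AG}, the proof rests on the theorems of \cite{AJS}, \cite{BM} and \cite{Gi} quoted in Sect.~3. The description of traces by derived fixed loci is standard, cf.\ \cite{BCHN}. The module $J$ of Sect.~4 is an additive version of the description of the homology of $\Fl_\gamma$ used in \cite{BAL}. The link between Ginzburg's theorem and Springer theory appears also in \cite{BS}. In Sect.~6 we draw on the study of small representations in \cite{Br1}, \cite{Re}, and on the idea of extending local systems to homogeneous bundles, cf.\ \cite{So}.

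\section{The small quantum group and its center}

\ssec{Root data}
Let $T\subset B\subset G$ be as usual, with Lie algebras $\ft\subset\fb\subset\g$ and Weyl group $W$. Fundamental weights $\omega_i$ are numbered as in Bourbaki. Put $S=\CC[\ft]$. Let $\Sh$ be its completion at $0$, with maximal ideal $\m$ and fraction field $K$.

The order $\ell$ of the root of unity is odd, larger than the Coxeter number, prime to the determinant of the Cartan matrix, and prime to $3$ in type $G_2$.

\ssec{Graded modules}
Following \cite{AJS}, consider $X$-graded modules over the De Concini--Kac quantum group with coefficients in $\Sh$. We require that they be finitely generated over $\Sh$, that the $\ell$-th powers of root vectors act by zero, and that the toric part act in degree $\lambda$ by the character $\lambda$ twisted by the universal character with values in $\Sh$. Let $\Ch$ be the summand of this category lying over $\fu_0$. The objects killed by $\m$ form the category $\C$.

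The lattice $X$ acts on $\Ch$ and $\C$, the element $\nu$ shifting the grading by $\ell\nu$. Over $K$ the category $\Ch$ becomes split semi-simple, and its simple objects are the deformed baby Verma modules.

The center of a category is the algebra of endomorphisms of its identity functor. We have $Z(\C)^X=Z(\fu_0)^T$, and there is a restriction map
$$\spc:Z(\Ch)\to Z(\C).$$

\ssec{The affine Springer fiber}\label{fiber}
Let $\check G$ be the Langlands dual group, with dual torus $\check T$. Let $\gamma=ts$, where $t$ is the loop parameter and $s\in\on{Lie}\check T$ is regular. Let $\Fl_\gamma$ be the corresponding affine Springer fiber in the affine flag variety of $\check G$. It is paved by affine spaces \cite{GKM}, and $X$ acts on it freely with compact quotient \cite{KL}. Therefore its equivariant homology
$$H=H_\bullet^{\check T}(\Fl_\gamma)\otimes_S\Sh$$
is free over $\Sh$ and finitely generated over $\Sh[X]$. The completed equivariant cohomology is $\Hom_{\Sh}(H,\Sh)$, and the ordinary cohomology is $\Hom_{\Sh}(H,\CC)$.

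By \cite[Theorem A]{BBSV} there is an $X$-equivariant isomorphism
$$\Hom_{\Sh}(H,\Sh)\simeq Z(\Ch),$$
under which restriction to the $\check T$-fixed points corresponds to the action on the deformed baby Verma modules. Its composition with $\spc$ factors through $H^\bullet(\Fl_\gamma)$. This defines $\ba$.

\section{The main result}

\begin{thm}\label{main}
Assume that $G$ is not of type $A$.

\smallskip\noindent{\em (1)}
The map $\spc$ is not surjective. Hence neither is $\ba$.

\smallskip\noindent{\em (2)}
The map $\ba:H^\bullet(\Fl_\gamma)^X\to Z(\fu_0)^T$ is not injective.

\smallskip\noindent{\em (3)}
If $G$ is of type $E_6$, $E_7$, $E_8$ or $F_4$, then $Z(\fu_0)^T$ is not contained in the image of $\spc$.
\end{thm}

\noindent{\it Remark.}
In the arXiv version of \cite{BBSV}, Theorem A also asserts that $\ba$ is an embedding. Part (2) shows that this clause does not hold outside type $A$. The isomorphism over $\Sh$ is not affected. We use it for part (2); the assertions about $\spc$ do not depend on \cite{BBSV} at all.

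\ssec{The general setting}\label{general}
Let $\B=\bigoplus\B_\mu$ be an $X$-graded algebra, free of finite rank over a commutative ring $S'$, and let $\B^\vee$ be the dual bimodule. We define a finitely generated $S'[X]$-module
$$C(\B)=\B^\vee_0[X]\big/\big(e^\mu\,a\phi-\phi a:\ a\in\B_\mu,\ \phi\in\B^\vee_{-\mu}\big).$$
Its formation commutes with base change.

Let $M$ be an $S'$-module. An $S'$-linear map $C(\B)\to M$ is a family of elements $z_\nu\in\B_0\otimes M$, $\nu\in X$, such that $z_{\nu+\mu}a=az_\nu$ for $a\in\B_\mu$. This is the same as a natural transformation $\on{Id}\to\on{Id}\otimes M$ on the category of graded $\B$-modules. Thus $C(\B)$ depends only on that category, with its $S'$-linear structure and its shift functors.

The category $\Ch$ is of this form (cf.\ Theorem~\ref{models}). We denote the resulting $\Sh[X]$-module by $C$. Let $\n\subset\Sh[X]$ be the ideal generated by $\m$ and the elements $e^\nu-1$. Then
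$$Z(\Ch)=\Hom_{\Sh}(C,\Sh),\qquad Z(\C)=(C/\m C)^*,\qquad Z(\fu_0)^T=(C/\n C)^*.$$

\ssec{A reformulation}\label{reform}
Let $M$ be a finitely generated module over $\Sh[X]$, over $S[X]=\CC[\ft\times T]$, or over $\CC[\ft\times\ft]$. In the last two cases $S$ acts through the first factor, and $\n$ denotes the ideal of $(0,1)$, resp.\ of $(0,0)$. ``Torsion'' and ``flat'' will always refer to $S$ or $\Sh$. Let $M'$ be the quotient of $M$ by its torsion. We consider two conditions:

\begin{itemize}
\item[(F)] The localization $M'_\n$ is flat.
\item[(T)] The torsion of $M$ is contained in $\n M$.
\end{itemize}

By the local criterion of flatness, (F) says that the first Koszul homology of $M'$, with respect to coordinates on $\ft$, has zero fiber at $\n$. Condition (T) says that $M$ and $M'$ have the same fiber at $\n$. By generic freeness, the torsion is the $f$-power torsion for a single $f$ such that $M_f$ is free. It follows that both conditions depend only on the completion of $M$ at $\n$. The same applies over any ground field.

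\begin{prop}\label{criteria}
{\em (a)} If $\spc$ is surjective, then $C$ satisfies {\em (F)}.

\smallskip\noindent{\em (b)}
If $\ba$ is injective on $X$-invariants, then $C$ satisfies {\em (F)}.

\smallskip\noindent{\em (c)}
If the image of $\spc$ contains $Z(\fu_0)^T$, then $C$ satisfies {\em (T)}.
\end{prop}

\begin{proof}
(a) Choose $c_i\in C$ lifting a basis of $C/\m C$. These elements generate $C/\m^kC$ for every $k$. For any finite set of indices, the assumption gives maps $z_j:C\to\Sh$ with $z_j(c_i)\equiv\delta_{ij}$ modulo $\m$. The matrix $(z_j(c_i))$ is invertible, so the $c_i$ form a basis of $C/\m^kC$ over $\Sh/\m^k$. By the local criterion $C_\n$ is flat, and in particular it equals $C'_\n$.

(b) The space $C\otimes K$ has a basis indexed by the baby Verma modules, and $H\otimes K$ has a basis indexed by the fixed points. Identify the two spaces. By Sect.~\ref{fiber}, the image of any element of $C$ pairs integrally with all of $\Hom_{\Sh}(H,\Sh)$. Since $H$ is free, this image lies in $H$.

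Thus $C'\subset H$, and the restriction of $\ba$ to $X$-invariants is the transpose of $C/\n C\to H/\n H$. If it is injective, then $C'_\n=H_\n$ by Nakayama's lemma, and this module is flat.

(c) Every map $C\to\Sh$ kills the torsion. By assumption, so does every functional on $C/\n C$.
\end{proof}

Hence Theorem~\ref{main} follows from the next statement.

\begin{thm}\label{gener}
{\em (1)} If $G$ is not of type $A$, then $C$ does not satisfy {\em (F)}.

\smallskip\noindent{\em (2)}
If $G$ is of type $E_6$, $E_7$, $E_8$ or $F_4$, then $C$ does not satisfy {\em (T)}.
\end{thm}

\section{De-equivariantization}

\ssec{The equivariant model}
Let $\gt=G\times_B\fb$. By \cite[Theorem 1.5.1]{BM}, there is a $G\times\mathbb G_m$-equivariant tilting generator $\CE$ on $\gt$, which is a vector bundle defined over $\ZZ[1/m]$ for some $m$. Put $A=\on{End}(\CE)^{op}$.

The canonical bundle of $\gt$ is $G$-equivariantly trivial. Grothendieck duality for $\gt\to\g$ therefore shows that $A$ is free over $\CC[\g]$, and that $A^\vee\simeq A$ as $G$-equivariant bimodules. The algebra
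$$A_\ft=A\otimes_{\CC[\g]}\CC[\ft]$$
is $X$-graded by the action of $T$.

We compare $A_\ft$ with $\Ch$ through positive characteristic. For $k=\overline{\mathbb F}_p$, let $\Ch_k$ be the category over $\Sh_k$ defined in the same way as $\Ch$, starting from $U(\g_k)$. We use the following two known results.

\begin{thm}\label{models}
{\em (a)} {\em (\cite[\S\S 14--16]{AJS}.)}
After enlarging $m$, there is an $X$-graded algebra $\B$, free of finite rank over $S_0=\ZZ[1/m][\ft]$, with the following property. The category $\Ch$, and the category $\Ch_k$ for all large $p$, are equivalent to the categories of finitely generated graded modules over $\B\otimes_{S_0}\Sh$ and $\B\otimes_{S_0}\Sh_k$, respectively.

\smallskip\noindent{\em (b)} {\em (\cite{BMR}, \cite[\S 1.6, \S 5.2]{BM}.)}
For large $p$, the completion of $U(\g_k)$ at the zero $p$-character and the Harish-Chandra character of the trivial module is Morita equivalent to the completion of $A_k$ at $0\in\g_k$. The equivalence is linear over the $p$-center, and it extends to $X$-graded modules.

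\smallskip\noindent
In both cases the equivalences commute with the shift functors.
\end{thm}

\begin{cor}\label{transfer}
The module $C$ satisfies {\em (F)}, resp.\ {\em (T)}, if and only if $C(A_\ft)$ does.
\end{cor}

\begin{proof}
Let $M$ be a finitely generated $S_0[X]$-module. We claim that for large $p$ each of the two conditions holds for $M\otimes k$ if and only if it holds for $M\otimes\CC$.

Choose $0\neq f\in S_0$ such that $M_f$ is free over $(S_0)_f$, and let $M'$ be the image of $M$ in $M_f$. For large $p$, the element $f$ is non-zero modulo $p$, and there is no $p$-torsion in $M'$, in $M'/fM'$, or in the Koszul homology of $M'$. Hence $M'\otimes k=(M\otimes k)'$, and the Koszul homology commutes with reduction modulo $p$. The three fibers which appear in Sect.~\ref{reform} are then obtained by base change from finitely generated $\ZZ[1/m]$-modules. This proves the claim.

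In Theorem~\ref{models}(b), set the $p$-th powers of root vectors equal to zero. We find that $\Ch_k$ is also the category of graded modules over the completion of $A_{\ft,k}$. The two resulting actions of $\Sh_k$ differ by the automorphism $h\mapsto h^p-h$ of this ring, which does not affect (F) or (T). So $C(\B)$ and $C(A_\ft)$ satisfy the same conditions modulo all large primes. It remains to apply the claim to both of them.
\end{proof}

\ssec{Traces of Hecke functors}
From now on we work over $\CC$. Let $g$ denote the universal point of $G$, so that $g(a)\in A\otimes\CC[G]$ for $a\in A$. Put
$$\CH=(A\otimes\CC[G])\big/\big(g(a)b-ba:\ a,b\in A\big),$$
where we divide by the $\CC[G]$-span of these elements.

This is a $G$-module with a compatible action of $\CC[\g\times G]$, and it is the counterpart for traces of the construction of \cite{AG}. Informally, $(\CH\otimes E)^G$ is the trace of the Hecke functor $E\otimes-$ on the category of $G$-equivariant $A$-modules, and the fiber of $\CH$ at $1\in G$ is $A/[A,A]$.

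For $g\in T$ and $a$ of weight $\mu$, the relation reads $e^\mu ab=ba$. Since $A^\vee\simeq A$, comparison with Sect.~\ref{general} gives
\begin{equation}\label{deeq}
C(A_\ft)\simeq\big(\CH\otimes_{\CC[\g\times G]}\CC[\ft\times T]\big)^T.
\end{equation}

\ssec{The commuting variety}
Consider the variety of quadruples $(x,y,x',y')\in\g^2\times\ft^2$ such that $[x,y]=0$ and the pair of semi-simple parts of $x,y$ is conjugate to $(x',y')$. Let $\fX$ be its normalization and put $\R=\CC[\fX]$.

The variety $\fX$ is finite over $\g^2$, and the locus where $x$ is regular semi-simple is $G/T\times\ft^{reg}\times\ft$. The group $G$ acts on $(x,y)$, and $W$ acts on $(x',y')$. The algebra $\R$ is bigraded by the degree in $(x,x')$ and the degree in $(y,y')$. We call the latter the {\it $y$-degree}. There is an involution exchanging $(x,x')$ and $(y,y')$.

\begin{thm}[Ginzburg \cite{Gi}]\label{ginzburg}
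{\em (a)} The variety $\fX$ is Cohen--Macaulay.

\smallskip\noindent{\em (b)}
Let $\CM$ be the direct image of the constant Hodge module under $\gt\to\g\times\ft$. It is the intersection cohomology module of $\g\times_{\ft/W}\ft$. Its associated graded with respect to the Hodge filtration is $G\times W$-equivariantly isomorphic to $\R$. Here $y,y'$ are the cotangent variables, and the grading is the $y$-degree, up to a shift.

\smallskip\noindent{\em (c)}
On $G\times_B(\fb\times\fb)$, consider the Koszul complex of $[x,y]$, viewed as a section of the bundle with fiber $[\fb,\fb]$. Its hypercohomology is $\R$, placed in degree $0$.
\end{thm}

Parts (a) and (b) are stated in \S\S 1.3--1.4 of {\it loc.cit.}, and (c) is the ``DG resolution'' described in \S 1.4 there. We set
$$N=\big(\R\otimes_{\CC[\g^2]}\CC[\ft^2]\big)^T,$$
where we restrict the variables $(x,y)$ to $\ft^2$. This is a finitely generated bigraded $\CC[\ft^2]$-module, on which $S$ acts through $x$.

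\begin{prop}\label{linear}
The exponential map identifies the completions of $C(A_\ft)$ and $N$ at $\n$.
\end{prop}

\begin{proof}
The bar resolution of $A$ gives a resolution of the diagonal of $\gt$ by sums of copies of $\CE\boxtimes\CE^*$. Pull it back along the map $\gt\times G\to\gt\times\gt$, $(q,g)\mapsto(q,gq)$. Each term becomes a sum of copies of ${\mathcal E}nd(\CE)\boxtimes\CO_G$, which has no higher cohomology. Taking sections, we obtain the Hochschild complex of $A$ with coefficients in $A\otimes\CC[G]$, one of the two actions being twisted by $g$. Hence $\CH$ is the zeroth hypercohomology of the derived pull-back of the diagonal.

The composite map to $G/B\times G/B$ is smooth, and the preimage of the diagonal of $G/B$ is $G\times_B(\fb\times B)$. So our pull-back is the Koszul complex, on this variety, of the section $\on{Ad}_g(x)-x$ of the bundle with fiber $\fb$.

Now make the flat base change to the completed local ring of $G$ at $1$, and write $g=\exp(y)$. The variety becomes the corresponding base change of $G\times_B(\fb\times\fb)$, and
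$$\on{Ad}_g(x)-x=\frac{e^{\on{ad}y}-1}{\on{ad}y}\,([y,x]).$$
The operator on the right is invertible. So our complex is isomorphic to the Koszul complex of $[x,y]\in\fb$.

Since $[x,y]\in[\fb,\fb]$, this complex has a filtration whose quotients are the complex of Theorem~\ref{ginzburg}(c) tensored with $\Lambda^j\ft^*[j]$, $j\geq0$. Its zeroth hypercohomology is therefore $\R$. Thus $\CH$ and $\R$ become $G$-equivariantly isomorphic after the base change. Restrict to $\ft\times T$, divide by $\n^k$, take $T$-invariants, and apply \eqref{deeq}.
\end{proof}

By Corollary~\ref{transfer} and Proposition~\ref{linear}, it suffices to prove Theorem~\ref{gener} with $N$ in place of $C$.

\section{Properties of the module $N$}

\ssec{The Springer correspondence}
For an irreducible representation $\chi$ of $W$, let $(O_\chi,\CL_\chi)$ be the corresponding nilpotent orbit and local system. We use the normalization in which the trivial representation corresponds to the regular orbit. Let $d_\chi$ be half the codimension of $O_\chi$ in the nilpotent cone. The values that we need can be read from the tables in \cite[\S 13.3]{Ca}.

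By $\Gamma(O_\chi,\CL_\chi)$ we mean the algebraic sections of the associated equivariant vector bundle.

\begin{prop}\label{springer}
There is a $G\times W$-equivariant decomposition of $\CC[\g^2]$-modules, compatible with the $y$-degree,
$$\R/(x')\simeq\bigoplus_\chi\ \chi\otimes M_\chi.$$
The module $M_\chi$ lives in $y$-degrees $\geq d_\chi$, and its component of $y$-degree $d_\chi$ is $\Gamma(O_\chi,\CL_\chi)$.
\end{prop}

\begin{proof}
The locus $x'=0$ in $\fX$ is finite over the variety of commuting pairs with $x$ nilpotent. As there are finitely many nilpotent orbits, it has dimension $\dim\g$, that is, codimension $\dim\ft$. By Theorem~\ref{ginzburg}(a), the coordinates of $x'$ form a regular sequence in $\R$.

Since, in addition, $\fX$ is finite over $\g^2=T^*\g$, the embedding $\g\times0\subset\g\times\ft$ is non-characteristic for the filtered module $\CM$. Hence the restriction of $\CM$, as a Hodge module, has associated graded $\R/(x')$, cf.\ \cite[\S 3.5]{Sa1}, \cite[Lemma 2.25]{Sa2}.

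By base change, this restriction is the Springer sheaf. The top cohomology of a Springer fiber is of Tate type, so it equals
$$\bigoplus_\chi\ \chi\otimes\on{IC}(O_\chi,\CL_\chi)(-d_\chi).$$
Let $n$ be the dimension of the nilpotent cone. In the convention for right D-modules, the Hodge filtration on the summand $\chi$ begins in degree $-\dim O_\chi-d_\chi=-n+d_\chi$. The lowest of these degrees belongs to the regular orbit, and it must be the degree of $1\in\R$. This gives the assertion about $y$-degrees.

It also fixes the action of $W$. Indeed, since $\CM$ is simple, its $W$-equivariant structure is unique up to a character, and $1\in\R$ is invariant.

Finally, let $\widetilde O\to O_\chi$ be the universal equivariant cover. By \cite{Sa3}, the lowest Hodge piece of $\on{IC}(O_\chi,\CL_\chi)$ is the $\CL_\chi$-component of the space of top-degree forms on a resolution of $\on{Spec}\CC[\widetilde O]$. This variety has rational singularities \cite[\S 6]{Br2}, and its canonical sheaf is trivialized by the invariant symplectic volume form. So the lowest piece is $\Gamma(O_\chi,\CL_\chi)$.
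\end{proof}

Let $P\subset\R$ be the algebra of polynomials in $(x',y')$, and $P_+$ its augmentation ideal.

\begin{cor}\label{bound}
The representation $\chi$ does not occur in $\R/P_+\R$ in total degrees $<2d_\chi$.
\end{cor}

\begin{proof}
It does not occur in $y$-degrees $<d_\chi$, and by symmetry the same holds for the other degree.
\end{proof}

\ssec{Restriction to the fixed points}\label{J}
The map $G/T\times\ft^2\to\g^2\times\ft^2$, $(g,z)\mapsto(gz,z)$, lifts to $\fX$. Let $\iota:\ft^2\to\fX$ be its restriction to $g=1$. For $F\in\R^T$ and $w\in W$ put
$$\res(F)_w(z)=F(\dot w\cdot\iota(z)),$$
where $\dot w\in N_G(T)$ represents $w$. This defines a homomorphism $\res:N\to\on{Fun}(W,P)$. It is an isomorphism over $\ft^{reg}$, so its kernel is the torsion of $N$ and its image is $N'$.

For a root $\alpha$, let $I_\alpha\subset P$ be the ideal of the subspace $(\ker\alpha)^2\subset\ft^2$. If $z$ lies in this subspace, then the connected centralizer of $\ker\alpha$ preserves the finite fiber of $\fX$ over $z$, and so fixes $\iota(z)$. Hence $N'$ is contained in
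$$J=\{(f_w)\in\on{Fun}(W,P):\ f_w\equiv f_{ws_\alpha}\bmod I_\alpha\ \text{ for all }w,\alpha\}.$$

Let us decompose $J$ under the group $N_G(T)/T$, which permutes the components by left translations. The multiplicity space of a representation $\sigma^*$ is
$$J(\sigma)=\{f\in P\otimes\sigma:\ (1\otimes(1-s_\alpha))f\in I_\alpha\otimes\sigma\ \text{ for all }\alpha\}.$$
Here $P$ acts by multiplication, and the action of $W$ on $\R$ corresponds to the diagonal action on $P\otimes\sigma$.

We will also use the standard description of the equivariant cohomology of $G/B$:
\begin{equation}\label{gkm}
S\otimes_{S^W}S\simeq\{(f_w)\in\on{Fun}(W,S):\ f_w\equiv f_{ws_\alpha}\bmod\alpha\}.
\end{equation}

\begin{lem}\label{onto}
If $N$ satisfies {\em (F)}, then $N'$ is free over $S$, and $N'=J$.
\end{lem}

\begin{proof}
The first Koszul homology of $N'$ is graded and has zero fiber at the origin, so it vanishes. Being graded and bounded below, $N'$ is then free. Hence it is the intersection of its localizations at the height one primes $\mathfrak p$ of $S$. It suffices to show that $N'_{\mathfrak p}=J_{\mathfrak p}$.

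Replace $f_w(z)$ by $f_w(w^{-1}z)$. Then the functions of $(x,y)$ act diagonally, and the congruences become $f_w\equiv f_{s_\alpha w}\bmod I_\alpha$. Choose $\alpha$ so that $\mathfrak p$ contains no root other than possibly $\pm\alpha$.

The algebra $N'$ contains the functions of $x$ and $x'$. So, by \eqref{gkm}, $N'_{\mathfrak p}$ contains the characteristic function of every pair $\{w,s_\alpha w\}$. On such a pair, the functions $1$, $\alpha(wx')$ and $\alpha(wy')$ restrict to
$$(1,1),\qquad(\alpha(x),-\alpha(x)),\qquad(\alpha(y),-\alpha(y)).$$
These generate the module of pairs congruent modulo $I_\alpha$.
\end{proof}

\begin{lem}\label{levi}
Let $L\supset T$ be a Levi subgroup with derived group $L'$. If $N$ satisfies {\em (F)}, then so does the corresponding module $N_{L'}$.
\end{lem}

\begin{proof}
Let $\fl^\circ$ be the set of $x\in\fl$ such that $\on{ad}x$ is invertible on $\g/\fl$. The action map $G\times\fl^\circ\to\g$ is smooth. Hence the subscheme of $\fX$ defined by the condition $x\in\fl^\circ$ is normal, and the locus where $x$ is regular semi-simple is dense in it.

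On this subscheme we have $y\in\fl$, so it is finite over the corresponding open part of the commuting variety of $\fl$. Its regular semi-simple locus consists of $|W/W_L|$ copies of $L/T\times\ft^{reg}\times\ft$. Therefore it is the disjoint union of $|W/W_L|$ copies of $\fX_L\times_\fl\fl^\circ$.

So over $\ft\cap\fl^\circ$ the module $N$ is a sum of copies of $N_L=N_{L'}\otimes\CC[\mathfrak z^2]$, where $\mathfrak z$ is the center of $\fl$. By Lemma~\ref{onto}, $N'$ is flat at every point. Taking a point $(x,0)$ with $x\in\mathfrak z\cap\fl^\circ$ gives the assertion.
\end{proof}

\section{Proof of Theorem \ref{gener}(1)}

\ssec{Reduction to three cases}
Every connected Dynkin diagram not of type $A$ contains one of $B_2$, $G_2$, $D_4$. By Lemma~\ref{levi}, we may assume that $G$ has one of these types.

Suppose that $N$ satisfies (F). By Lemma~\ref{onto}, $J/P_+J$ is a quotient of $(\R/P_+\R)^T$. Denoting the total degree by a subscript, we obtain from Corollary~\ref{bound}:

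\smallskip
\noindent($*$) {\it For every $\sigma$ and every $n<2d_\chi$, the $\chi$-isotypic component of $J(\sigma)_n$ is contained in $P_1\cdot J(\sigma)_{n-1}$.}
\smallskip

In each case we will contradict ($*$), starting from a non-special orbit.

\ssec{Types $B_2$ and $G_2$}
Let $\chi$ correspond to the minimal orbit. It is one-dimensional, different from $1$ and $\sgn$, and $d_\chi\geq2$. Put $\sigma=\chi\otimes\sgn$.

Then $J(\sigma)$ is the intersection of the ideals $I_\alpha$ over all roots of one of the two lengths. Two of these roots are non-proportional, so $J(\sigma)_1=0$. On the other hand, the determinant $x'\wedge y'$ lies in every $I_\alpha$. It spans a copy of $\sgn\otimes\,\sigma=\chi$ in $J(\sigma)_2$. This contradicts ($*$).

\medskip
\noindent{\it Remark.}
Here one can check that $N'\neq J$ without Proposition~\ref{springer}. By Theorem~\ref{ginzburg}(c) and Bott's formula, the part of $\R$ of bidegree $(1,1)$ which is odd under the involution is $\Lambda^2\g\oplus\g\oplus\CC\oplus V$, where $V$ is irreducible of dimension $5$, resp.\ $7$. The element $-1\in N_G(T)/T$ fixes a subspace of dimension $\leq3$ in its zero weight space. But it fixes a subspace of dimension $|W|/2\geq4$ in $(x'\wedge y')\cdot\on{Fun}(W,\CC)\subset J$.

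\ssec{Type $D_4$}
Let $\sigma$ be the two-dimensional irreducible representation, which factors through $W\to S_4\to S_3$. We have $\sigma\otimes\sgn\simeq\sigma$. It corresponds to the orbit $(3,2,2,1)$, so $d_\sigma=4$. The representation $\tau=\ft\otimes\sigma$ is irreducible and corresponds to the orbit $(3,3,1,1)$, so $d_\tau=3$.

Let $(x_i,y_i)$, $1\leq i\leq4$, be the standard coordinates of $(x',y')$. An anti-invariant element of $P$ is a combination of determinants $\det(m_j(x_i,y_i))$, where $m_1,\dots,m_4$ are distinct monomials whose degrees have the same parity. Hence there are no anti-invariants of degree $<6$, and in degree $6$ we have
$$\Omega=\det(1,\ x_i^2,\ x_iy_i,\ y_i^2).$$

\begin{lem}\label{four}
The group $W$ acts trivially on $J(\sigma)_4$.
\end{lem}

\begin{proof}
The positive roots split into three sets $\Phi_1,\Phi_2,\Phi_3$, according to the image of $s_\alpha$ in $S_3$. Each set consists of four mutually orthogonal roots. Let $a_1,a_2,a_3\in\sigma^*$ be the corresponding roots of $S_3$, with $a_1+a_2+a_3=0$. Then $f\in J(\sigma)$ if and only if
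$$a_i(f)\in\bigcap_{\alpha\in\Phi_i}I_\alpha=\prod_{\alpha\in\Phi_i}I_\alpha,\qquad i=1,2,3.$$
An element of degree $4$ of this product changes sign under each $s_\alpha$, $\alpha\in\Phi_i$.

Let $f\in J(\sigma)_4$ and $\alpha\in\Phi_1$, and put $f'=f-s_\alpha\cdot f\in J(\sigma)_4$. Since $s_\alpha$ changes the signs of both $a_1$ and $a_1(f)$, we have $a_1(f')=0$. So $a_2(f')=-a_3(f')$ changes sign under all reflections from $\Phi_2\cup\Phi_3$. These generate $W$. Thus $a_2(f')$ is an anti-invariant of degree $4$, and $f'=0$. The same argument applies to $\Phi_2$ and $\Phi_3$.
\end{proof}

Being anti-invariant, $\Omega$ lies in every $I_\alpha$. So $\Omega\otimes\sigma$ is a copy of $\sigma$ in $J(\sigma)_6$. Since $6<2d_\sigma$, it is contained in $P_1\cdot J(\sigma)_5$. As $P_1\simeq\ft\oplus\ft$, it follows that $\tau$ occurs in $J(\sigma)_5$.

Since $5<2d_\tau$, the representation $\tau$ then occurs in $P_1\cdot J(\sigma)_4$. But by Lemma~\ref{four} this space is a sum of copies of $\ft$. This contradiction proves Theorem~\ref{gener}(1), and with it parts (1) and (2) of Theorem~\ref{main}.

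\section{Proof of Theorem \ref{gener}(2)}

\ssec{Small representations}
Let $\overline\R$ be the fiber of $\R$ at $0\in\g^2$, so that $N/\n N=\overline\R{}^T$.

An irreducible representation $E$ with weights in the root lattice is called {\it small} if no weight of $E$ is twice a root. Let $E_0$ be its zero weight space. Broer's theorem \cite{Br1} says that, for small $E$, every $W$-equivariant polynomial map $\ft\to E_0$ extends to a $G$-equivariant polynomial map $\g\to E$.

\begin{lem}\label{lift}
For small $E$, the map $(\R\otimes E)^G\to J(E_0)$, $F\mapsto F\circ\iota$, is bijective.
\end{lem}

\begin{proof}
It is injective because $G\cdot\iota(\ft^2)$ is dense. An element $f\in J(E_0)$ defines a rational equivariant map $F:\fX\to E$ by $F(g\cdot\iota(z))=gf(z)$. We have to show that $F$ is regular in codimension one.

Consider the open set where $x$ is regular. By Kostant's theorem we can write there $y=\sum c_i\nabla p_i(x)$, where the $p_i$ are the basic invariants and the $c_i$ are regular invariant functions. Put
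$$\widetilde f(x',c)=f\Big(x',\sum c_i\nabla p_i(x')\Big).$$
If $\alpha(x')=0$, then $\alpha(\nabla p_i(x'))=0$, so $\widetilde f(x',c)$ is fixed by $s_\alpha$. By \eqref{gkm}, it follows that $\widetilde f=\sum q_j(x',c)h_j(x')$, where the $q_j$ are polynomials and the $h_j:\ft\to E_0$ are $W$-equivariant. Extend the $h_j$ to $\g$ by Broer's theorem. Then $F=\sum q_j(x',c)h_j(x)$, so $F$ is regular on our open set. By symmetry, it is also regular where $y$ is regular.

The remaining locus has codimension $\geq2$. Indeed, the commuting pairs for which $x$ lies in a decomposition class with Levi subalgebra $\fl$ have codimension equal to the semi-simple rank of $\fl$. If this rank is $1$ and $x$ is not regular, then $x$ is semi-simple and $y$ ranges over $\fl$. A general such $y$ is regular.
\end{proof}

\begin{prop}\label{torsion}
Suppose that $\overline\R$ contains $E^*$, where $E$ is small and $E_0$ is a reducible $W$-module. Then $N$ does not satisfy {\em (T)}.
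\end{prop}

\begin{proof}
Write $E_0=\sigma_1\oplus\sigma_2$ with both summands non-zero. By Lemma~\ref{lift},
$$(\R\otimes E)^G=J(\sigma_1)\oplus J(\sigma_2).$$
One of the two summands, say the first, contains an element $F$ with non-zero image in $\overline\R\otimes E$. As $E$ is irreducible, the corresponding map $E^*\to\overline\R$ is injective.

Choose a non-zero $\xi\in(E^*)_0$ vanishing on $\sigma_1$. The function $\langle\xi,F\rangle\in\R^T$ has non-zero image in $N/\n N$. On the other hand, it is killed by $\res$, since $F(\dot w\cdot\iota(z))\in\sigma_1$ for all $w$ and $z$. Hence it is a torsion element of $N$.
\end{proof}

\ssec{The representation $E$}
Let $G$ be of type $E_6$, $E_7$, $E_8$ or $F_4$. Let $V$ be the adjoint representation in the first three cases, and the $26$-dimensional one in the last. Then $\Lambda^2V=\g\oplus E$, where $E$ is irreducible and self-dual. Its highest weight $\lambda$ is listed below, together with a nilpotent orbit $O$ and a vertex $i$.
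$$
\begin{array}{c|cccc}
G&E_6&E_7&E_8&F_4\\ \hline
\lambda&\omega_4&\omega_3&\omega_7&\omega_3\\
\dim E&2925&8645&30380&273\\
O&D_4(a_1)&D_4(a_1)&D_4(a_1)&F_4(a_3)\\
i&4&3&7&2
\end{array}
$$

The non-zero weights of $V$ are the roots of minimal length, each with multiplicity one. Hence $E$ is small. Since $\ft$ kills $V_0$, the non-zero $W$-module $\Lambda^2V_0$ lies in $E_0$. Its codimension is the number of positive roots of minimal length minus the rank, which is positive. So $E_0$ is reducible.

\begin{prop}\label{generator}
There is an irreducible equivariant local system $\CL$ on $O$ such that $E$ occurs in the fiber of the $\CC[\g]$-module $\Gamma(O,\CL)$ at $0$. It has rank $1$ in types $E_6,E_7,E_8$, and rank $3$ in type $F_4$.
\end{prop}

\begin{proof}
The weighted Dynkin diagram of $O$ is $2\check\omega_i$. Let $\g=\bigoplus\g_j$ be the grading defined by $\check\omega_i$. Let $Q$ be the parabolic subgroup with Lie algebra $\g_{\geq0}$, and put $Y=G\times_Q\g_{>0}=T^*(G/Q)$. The map $Y\to\overline O$ is proper, and it is an isomorphism over $O$. The preimage of $O$ is defined by the condition that the component in $\g_1$ lie in the open orbit of the Levi subgroup.

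In the four cases we have $\g_1=\CC^2\otimes U$, where $U$ is $\CC^3\otimes\CC^3$, $\Lambda^2\CC^6$, $\CC^{27}$ and $\on{Sym}^2\CC^3$, respectively. The space $U$ carries an invariant cubic form, so an element of $\g_1$ defines a binary cubic. Its discriminant, of degree $12$, is the unique irreducible relative invariant \cite[\S 7]{SK}. Thus $Y\setminus O$ contains a single prime divisor $D$.

For a dominant weight $\mu$, let $\CV_\mu$ be the pull-back to $Y$ of the globally generated irreducible homogeneous bundle on $G/Q$ attached to $\mu$. In all four cases $\langle\omega_i,\check\omega_i\rangle=6$, so the discriminant has weight $-2\omega_i$. This gives an equivariant isomorphism
$$\CV_{2\omega_i}\simeq\CO_Y(-D).$$

In types $E_6,E_7,E_8$ put $\CV=\CV_\lambda$, which is a line bundle. In type $F_4$ put $\CV=\CV_{\omega_4}$; it has rank $3$, and $\Lambda^2\CV=\CV_\lambda$. In all cases $\det\CV=\CV_{\omega_i}$.

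The connected stabilizer of a point of $O$ acts trivially on the fiber of $\CV$. In the first three cases this holds because $\CV^{\otimes2}|_O$ is equivariantly trivial. In type $F_4$ it holds because $O$ is distinguished. So $\CV|_O$ and $\CL:=\CV_\lambda|_O$ are equivariant local systems. We claim that
\begin{equation}\label{extend}
\Gamma(O,\CL)=\Gamma(Y,\CV_\lambda).
\end{equation}

Functions on a finite cover of $O$ are integral over $\CC[O]=\CC[Y]$. Hence any section over $O$ of an equivariant local system has bounded coefficients in a flat frame near $D$. Let $\delta$ be a local equation of $D$ at a general point. The bounded sections form a lattice with a basis $\delta^{c_j}v_j$, where the $v_j$ are flat eigenvectors of the monodromy and $0\leq c_j<1$.

Apply this to $\CV|_O$. Being globally generated, $\CV$ is contained in the lattice of bounded sections. A local generator of $\det\CV$ vanishes to order $1/2$ in a flat frame, because $(\det\CV)^{\otimes2}\simeq\CO_Y(-D)$. So the colength of $\CV$ in this lattice is $\frac12-\sum c_j$. This is a non-negative integer, and hence it is zero. Thus $\CV$ is the lattice of bounded sections, and $\sum c_j=\frac12$.

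In type $F_4$ it follows that $\Lambda^2\CV$ has the basis $\delta^{c_j+c_k}v_j\wedge v_k$ with $c_j+c_k<1$. So it too is the lattice of bounded sections. In every case, therefore, a section of $\CL$ over $O$ extends to a section of $\CV_\lambda$ across $D$. This proves \eqref{extend}.

The right-hand side of \eqref{extend} is graded by dilations of the fibers of $Y\to G/Q$. By the Borel--Weil theorem its lowest component is $E$, and this component survives in the fiber at $0$.

Finally, $\check\omega_i$ acts by a scalar on the $Q$-module defining $\CV_\lambda$, so equivariant endomorphisms of $\CL$ commute with dilations. They therefore act by scalars on $E$. As $E$ generates $\CL$, they are scalars, and $\CL$ is irreducible.
\end{proof}

\ssec{End of the proof}
By \cite[\S 13.3]{Ca}, all irreducible equivariant local systems on the four orbits above occur in the Springer correspondence, with the exception of one local system of rank $1$ on $F_4(a_3)$. Hence $(O,\CL)=(O_\chi,\CL_\chi)$ for some $\chi$.

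By Proposition~\ref{springer}, $\Gamma(O,\CL)$ is then a $G$-equivariant quotient of the $\CC[\g^2]$-module $\R$, with the coordinates of $y$ acting by zero. By Proposition~\ref{generator}, $E\simeq E^*$ occurs in $\overline\R$. So Proposition~\ref{torsion} applies. This proves Theorem~\ref{gener}(2), and completes the proof of Theorem~\ref{main}.

\end{document}
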